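\documentclass{amsart}

\usepackage{amsfonts}
\usepackage{amssymb}

\numberwithin{equation}{section}

\theoremstyle{plain}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\providecommand{\Ent}{\mathop{\rm Ent}\nolimits}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}

\begin{document}

\title[A Balog-Szemer{\'e}di-type lemma]{A non-abelian Balog-Szemer{\'e}di-type lemma with polynomial dependence on the number of factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a finite subset of a group with $|A^2| \leq K|A|$. For every $k \in \N$ we find a symmetric neighbourhood of the identity $S$ satisfying
\begin{equation*}
S^k \subset A^2A^{-2} \textrm{ and } |S| \geq (2k)^{-O(\log^2 2K)}|A|.
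\end{equation*}
\end{abstract}

\maketitle

\setcounter{section}{1}

Let $A$ be a finite subset of a group $G$ with $|A^2| \leq K|A|$. If $A$ were a subgroup, we could multiply its elements together indefinitely without leaving it. In general there is a useful substitute: a large set, any $k$ of whose elements have their product in $A^2A^{-2}$. Finding such a set is the first step in the structure theory of approximate groups \cite{BGT}, and in this note we are concerned with how large it can be made.

Call $S \subset G$ a \emph{symmetric neighbourhood of the identity} if it contains $1_G$ and is closed under inversion. Sanders \cite{San10} constructed one with $S^k \subset A^2A^{-2}$ and $|S| \geq \exp(-K^{O(k)})|A|$, and Croot and Sisask \cite{CS} improved the bound to $\exp(-O(k^2K\log 2K))|A|$. The best known dependence on $K$ comes from a later refinement of their method.
\begin{theorem}[{\cite[\S 4]{San12}}]\label{thm.old}
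Let $U,V$ be finite non-empty subsets of a group with $|UV| \leq K\min\{|U|,|V|\}$, and let $k \in \N$. Then some symmetric neighbourhood of the identity $S$ satisfies
\begin{equation*}
S^k \subset U^{-1}UVV^{-1} \textrm{ and } |S| \geq \exp(-O(k^2\log^2 2K))|UV|.
\end{equation*}
\end{theorem}
Lemma \ref{lem.red} below transfers this bound to $A^2A^{-2}$. The proof approximates a convolution to within about $1/k$ by random sampling, and the $k^2$ in the exponent reflects the number of samples required.

Recent work on effective forms of the Breuillard-Green-Tao theorem \cite{JT,QS} avoids this exponential loss in $k$ at the price of higher powers of $\log K$. For example, when $A$ is a $K$-approximate group, the pseudometric announced by Jing and Tran \cite{JT} yields a set $S$ with $S^k \subset A^6$ and $|S| \geq \exp(-O(\log^9 K + \log^6 K \log k))|A|$. We show that there is no price to pay: the $k^2$ in Theorem \ref{thm.old} can be replaced by $\log 2k$.
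\begin{theorem}\label{thm.main}
Let $A$ be a finite non-empty subset of a group with $|A^2| \leq K|A|$, and let $k \in \N$. Then some symmetric neighbourhood of the identity $S$ satisfies
\begin{equation*}
S^k \subset A^2A^{-2} \textrm{ and } |S| \geq (2k)^{-O(\log^2 2K)}|A|.
\end{equation*}
\end{theorem}
All implied constants are absolute and effective. Polynomial decay in $k$ is best possible. Indeed, the box $A=\{-n,\dots,n\}^D \subset \Z^D$ with $n \geq k$ has doubling at most $K=2^D$, and any admissible $S$ lies in $[-4n/k,4n/k]^D$, so that
\begin{equation}\label{eqn.box}
|S| \leq (k/5)^{-\log_2 K}|A|.
\end{equation}
The theorem also improves on what the literature gives for dense subsets of abelian groups. There one can shrink the Bohr sets found in $2A-2A$ by Fei \cite{Fei} and by Hosseini, Kelley and Lovett \cite{HKL}, but this leads to a power of $k$ which is cubic in the logarithm of the density.

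The gain carries over to the almost invariant pairs constructed in \cite{San10}. If $|A^3| \leq K|A|$ then $|A^2A^{-2}A| \leq (2K)^{O(1)}|A|$ by the product set estimates of \cite{Tao}, and the chain $A \subset SA \subset \dots \subset S^kA$ lies inside $A^2A^{-2}A$. Given $\epsilon \in (0,1]$ we may therefore take $k=O(\epsilon^{-1}\log 2K)$ and find a member $A'$ of the chain with
\begin{equation*}
|SA'| \leq (1+\epsilon)|A'|, \textrm{ where } |S| \geq (\epsilon^{-1}\log 4K)^{-O(\log^2 2K)}|A|.
\end{equation*}
Theorem \ref{thm.old} would only give $|S| \geq \exp(-O(\epsilon^{-2}\log^4 2K))|A|$.

We begin the proof of Theorem \ref{thm.main} by moving to a setting in which longer products are under control.
\begin{lemma}\label{lem.red}
Let $A$ be a finite non-empty subset of a group with $|A^2| \leq K|A|$. Then there are a finite symmetric neighbourhood of the identity $H$, a set $V \subset H$ and a number $L \geq 1$ with $L=O(\log 2K)$ such that
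\begin{equation*}
VV^{-1}VV^{-1} \subset A^2A^{-2}, \quad |V| \geq e^{-L}|A| \quad \textrm{and} \quad |H^n| \leq e^{nL}|V| \textrm{ for all } n \in \N.
\end{equation*}
\end{lemma}
\begin{proof}
By \cite[Corollary 4.7]{Tao} there are a symmetric neighbourhood of the identity $H$ with $|H| \leq (2K)^{O(1)}|A|$, and sets $X,Y$ of size at most $(2K)^{O(1)}$, such that $A \subset HX$ and $H^2 \subset YH$. In particular $|H^n| \leq |Y|^{n-1}|H|$.

The numbers $|A \cap zA^{-1}|$ with $z \in A^2$ sum to $|A|^2$, so for some $z$ the set $A_1:=A \cap zA^{-1}$ has size at least $|A|/K$. We have $A_1^{-1}A_1 \subset AA^{-1}$, whence $A_1A_1^{-1}A_1A_1^{-1} \subset A^2A^{-2}$. Choose $x \in X$ so that $V:=A_1x^{-1} \cap H$ has size at least $|A_1|/|X|$. Since $VV^{-1} \subset A_1A_1^{-1}$, the lemma follows on taking $L$ to be a large multiple of $\log 2K$.
\end{proof}
From now on $H$, $V$ and $L$ are as in the lemma, and $E:=V^{-1}V \subset H^2$. All functions on $G$ are real-valued and finitely supported, and this includes probability measures. We write $\langle f,\phi\rangle:=\sum_y f(y)\phi(y)$, and $\mu_X$ for the uniform probability measure on a set $X$. Translation and convolution are given by
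\begin{equation*}
(gf)(y):=f(g^{-1}y) \textrm{ and } \pi \ast f := \sum_{g \in G}\pi(g)\,gf.
\end{equation*}
We shall examine a function $f$ through the averages
\begin{equation*}
Tf(u):=\frac{1}{|V|}\sum_{v \in V}\langle f,1_{uvE}\rangle, \textrm{ which satisfy } T(gf)(u)=Tf(g^{-1}u).
\end{equation*}
Put $F:=T\mu_V$, so that $F(u)$ is the proportion of pairs $(v,v') \in V \times V$ with $v' \in uvE$. Then $0 \leq F \leq 1$, and
\begin{equation}\label{eqn.F}
F(1_G)=1, \textrm{ while } F(u)=0 \textrm{ unless } u \in VV^{-1}VV^{-1} \subset H^4.
\end{equation}

The proof of Theorem \ref{thm.old} looks for almost-periods of $F$ itself. Our main proposition says that, after $F$ is perturbed by a small but fixed amount, almost-periods of any desired accuracy become far more common.
\begin{proposition}\label{prop.ap}
For each $\eta \in (0,1/2]$ there are a function $w$ on $G$ and a set $B \subset H$ with $|B| \geq \eta^{O(L^2)}|H|$ such that
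\begin{enumerate}
\item $|w(u)-F(u)| \leq 1/10$ for all $u \in H^6$;
\item $|w(su)-w(u)| \leq \eta$ for all $s \in B^{-1}B$ and $u \in H^4$.
\end{enumerate}
\end{proposition}
The first error is incurred only once when we multiply $k$ elements together, and so the theorem follows quickly.
\begin{proof}[Proof of Theorem \ref{thm.main}]
Take $\eta:=1/(2k)$ in Proposition \ref{prop.ap} and put $S:=B^{-1}B \subset H^2$. This is a symmetric neighbourhood of the identity, and it is large enough because $|S| \geq |B|$ and $|H| \geq e^{-L}|A|$. We show by induction on $j \leq k$ that every $u \in S^j$ satisfies
\begin{equation*}
u \in VV^{-1}VV^{-1} \textrm{ and } w(u) \geq 9/10 - j\eta.
\end{equation*}
For $j=0$ this follows from (\ref{eqn.F}) and part (1) of the proposition. Suppose that it holds for some $j<k$, and let $u \in S^j$ and $s \in S$. As $u \in H^4$, part (2) gives $w(su) \geq 9/10-(j+1)\eta \geq 2/5$. As $su \in H^6$, part (1) now gives $F(su)>0$, and so $su \in VV^{-1}VV^{-1}$ by (\ref{eqn.F}). This completes the induction, and $S^k \subset A^2A^{-2}$ by Lemma \ref{lem.red}.
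\end{proof}
The function $w$ will be $Tf$, where $f$ is obtained from $\mu_V$ by repeatedly averaging over translates. To track the process put $p:=1+1/L$ and $q:=L+1$, and introduce the pair of translation invariant norms
\begin{equation*}
\|f\|:=|V|^{1/q}\|f\|_{\ell^p(G)} \textrm{ and } \|\phi\|_*:=|V|^{-1/q}\|\phi\|_{\ell^q(G)}.
\end{equation*}
H{\"o}lder's inequality gives $|\langle f,\phi\rangle| \leq \|f\|\|\phi\|_*$, and the normalisation is such that
\begin{equation}\label{eqn.norms}
\|\mu_V\|=1 \textrm{ and } \|1_{xE}\|_* = (|E|/|V|)^{1/q} \leq e^2 \textrm{ for all } x \in G.
\end{equation}
Since $1<p \leq 2$ we also have the uniform convexity inequality \cite[Proposition 3]{BCL}, which in our notation reads
\begin{equation}\label{eqn.uc}
\frac{\|f+\xi\|^2+\|f-\xi\|^2}{2} \geq \|f\|^2+\frac{1}{L}\|\xi\|^2 \textrm{ for all functions } f,\xi.
\end{equation}

Given $\tau \geq 0$, say that a probability measure $\pi$ is \emph{$\tau$-subgaussian for $f$} if
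\begin{equation*}
\sum_{g \in G}\pi(g)\exp\langle gf-\pi \ast f,\phi\rangle \leq \exp(\tau\|\phi\|_*^2) \textrm{ for all functions } \phi.
\end{equation*}
The point of this definition is that the parameter is \emph{additive}: if $P$ is $\tau$-subgaussian for $f$, and $\pi$ is $\tau'$-subgaussian for $f':=P \ast f$, then $\pi \ast P$ is $(\tau+\tau')$-subgaussian for $f$. To see this, write
\begin{equation*}
\langle ghf - \pi \ast P \ast f,\phi\rangle = \langle hf-P \ast f, g^{-1}\phi\rangle + \langle gf'-\pi \ast f',\phi\rangle,
\end{equation*}
exponentiate, and average first over $h$ with respect to $P$ and then over $g$ with respect to $\pi$. A point mass is $0$-subgaussian for every function, so in particular translating $P$ on the left does not affect its parameter.

Averaging with a subgaussian measure has little effect on $Tf$. We measure the effect with the seminorm
\begin{equation*}
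N(\xi):=\max_{u \in H^{11}}|T\xi(u)|.
\end{equation*}
\begin{lemma}\label{lem.conc}
Let $\epsilon>0$, and let $\pi$ be $\tau$-subgaussian for $f$ with $\tau \leq 2^{-13}\epsilon^2/L$. Then
\begin{equation*}
\pi(\{g \in G: N(gf-\pi \ast f) \leq \epsilon\}) \geq 1/2.
\end{equation*}
\end{lemma}
\begin{proof}
Put $\lambda:=16L/\epsilon$. If $u \in H^{11}$ then the elements $uv$ with $v \in V$ are distinct and lie in $H^{12}$. By Jensen's inequality, any function $\xi$ therefore has
\begin{equation*}
\exp(\lambda N(\xi)) \leq \frac{1}{|V|}\sum_{x \in H^{12}}\big(\exp\langle \xi,\lambda 1_{xE}\rangle + \exp\langle \xi,-\lambda 1_{xE}\rangle\big).
\end{equation*}
Take $\xi=gf-\pi \ast f$ and average over $g$. Using (\ref{eqn.norms}) and $|H^{12}| \leq e^{12L}|V|$ we get
\begin{equation*}
\sum_{g \in G}\pi(g)\exp(\lambda N(gf-\pi \ast f)) \leq 2e^{12L}\exp(e^4\lambda^2\tau) \leq 2e^{14L}.
\end{equation*}
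By Markov's inequality, the set of $g$ with $N(gf-\pi \ast f)>\epsilon$ has $\pi$-measure at most $2e^{14L-16L}<1/2$.
\end{proof}
The proposition is proved by iterating the next dichotomy. Either $f$ can be averaged so as to lower its norm, at a proportionate cost in the subgaussian parameter, or it is already very stable under many translations. We write $\Ent(\pi):=-\sum_g \pi(g)\log \pi(g)$ for the Shannon entropy.
\begin{lemma}\label{lem.it}
Let $f$ be a function with $\|f\| \leq 1$, and let $d>0$ and $J \in \N$. Then there is a probability measure $\pi$ supported on $H$ for which one of the following holds:
\begin{enumerate}
\item for some $\delta \geq 2^{-J}$ the measure $\pi$ is $(\delta L/4d)$-subgaussian for $f$, and
\begin{equation*}
\|\pi \ast f\|^2 \leq \|f\|^2-\delta;
\end{equation*}
\item the measure $\pi$ is $(2^{-J}L/4d)$-subgaussian for $f$, and
\begin{equation*}
\Ent(\pi) \geq \log|H|-(J+1)d.
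\end{equation*}
\end{enumerate}
\end{lemma}
\begin{proof}
For a probability measure $\pi$ on $H$ and a real $m>0$ put
\begin{equation*}
\Delta(\pi):=\|f\|^2-\|\pi \ast f\|^2 \textrm{ and } \Psi_m(\pi):=\Ent(\pi)-m\Delta(\pi).
\end{equation*}
The triangle inequality shows that $0 \leq \Delta(\pi) \leq 1$. By compactness $\Psi_m$ has a maximiser, and we claim that any maximiser $\pi$ is $(L/4m)$-subgaussian for $f$.

First, $\pi$ is positive on all of $H$. Otherwise we could move a small mass $t$ to a point where $\pi$ vanishes, gaining $t\log(1/t)-O_\pi(t)$ in entropy while changing $\Delta$ by only $O(t)$.

Now let $\pi'$ be any probability measure on $H$. Put $\xi:=(\pi'-\pi) \ast f$ and
\begin{equation*}
h(t):=\Ent(\pi+t(\pi'-\pi)) \textrm{ and } R(t):=\|\pi \ast f+t\xi\|^2.
\end{equation*}
Both functions are defined and differentiable near $t=0$, since $\pi$ is positive and $p>1$. Maximality gives $h'(0)+mR'(0)=0$. As $h'(0)=-\sum_g(\pi'(g)-\pi(g))\log\pi(g)$, we have
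\begin{equation*}
h(1)=h(0)+h'(0)-D, \textrm{ where } D:=\sum_{g \in H}\pi'(g)\log\frac{\pi'(g)}{\pi(g)}.
\end{equation*}
By (\ref{eqn.uc}) the continuous function $R(t)-t^2\|\xi\|^2/L$ is midpoint convex, hence convex, and so
\begin{equation*}
R(1) \geq R(0)+R'(0)+\|\xi\|^2/L.
\end{equation*}
Combining these facts, and using maximality once more, we obtain
\begin{equation}\label{eqn.te}
0 \geq \Psi_m(\pi')-\Psi_m(\pi) \geq -D+\frac{m}{L}\|\xi\|^2.
\end{equation}
Given a function $\phi$, apply this with
\begin{equation*}
\pi'(g):=Z^{-1}\pi(g)\exp\langle gf-\pi \ast f,\phi\rangle,
\end{equation*}
where $Z$ is the normalising constant. For this choice $D=\langle \xi,\phi\rangle-\log Z$, and so
\begin{equation*}
\log Z \leq \|\xi\|\|\phi\|_*-\frac{m}{L}\|\xi\|^2 \leq \frac{L}{4m}\|\phi\|_*^2.
\end{equation*}
This proves the claim.

For $0 \leq j \leq J$ put $m_j:=2^jd$ and let $\pi_j$ maximise $\Psi_{m_j}$. By the claim, $\pi_j$ is $(2^{-j}L/4d)$-subgaussian for $f$. If $\Delta(\pi_j) \geq 2^{-j}$ for some $j$, then the first alternative holds with $\pi=\pi_j$ and $\delta=2^{-j}$. If not, then for each $j<J$ we have
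\begin{equation*}
\Psi_{m_{j+1}}(\pi_{j+1}) \geq \Psi_{m_{j+1}}(\pi_j)=\Psi_{m_j}(\pi_j)-m_j\Delta(\pi_j) \geq \Psi_{m_j}(\pi_j)-d.
\end{equation*}
Moreover $\Psi_{m_0}(\pi_0) \geq \Psi_d(\mu_H) \geq \log|H|-d$. Hence
\begin{equation*}
\Ent(\pi_J) \geq \Psi_{m_J}(\pi_J) \geq \log|H|-(J+1)d,
\end{equation*}
and the second alternative holds with $\pi=\pi_J$.
\end{proof}
\begin{proof}[Proof of Proposition \ref{prop.ap}]
Put $d:=2^{18}L^2$ and $\tau:=L/4d=2^{-20}/L$, and let $J$ be the least integer with $2^{-J} \leq \eta^2$. We construct probability measures $P_0,P_1,\dots$ on $G$ such that, writing $f_i:=P_i \ast \mu_V$,
\begin{enumerate}
\item[(a)] $\|f_i\|^2 \leq 1-i2^{-J}$;
\item[(b)] $P_i$ is $\tau(1-\|f_i\|^2)$-subgaussian for $\mu_V$;
\item[(c)] $|Tf_i(u)-F(u)| \leq 1/10$ for all $u \in H^6$.
\end{enumerate}
The point mass at $1_G$ serves as $P_0$. Given $P_i$, apply Lemma \ref{lem.it} to $f_i$, and stop if the second alternative holds.

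Otherwise let $\pi$ and $\delta$ be as in the first alternative, and put $Q:=\pi \ast P_i$ and $f':=Q \ast \mu_V=\pi \ast f_i$. Then $\|f'\|^2 \leq \|f_i\|^2-\delta$. By additivity $Q$ is subgaussian for $\mu_V$ with parameter
\begin{equation*}
\tau(1-\|f_i\|^2)+\tau\delta \leq \tau(1-\|f'\|^2) \leq \tau.
\end{equation*}
Thus $Q$ has the properties (a) and (b) required of $P_{i+1}$, and so does any left translate of $Q$. We choose the translate so as to restore (c). By (c) at stage $i$ and (\ref{eqn.F}),
\begin{equation*}
9/10 \leq Tf_i(1_G)=\sum_{g \in G}P_i(g)F(g^{-1}) \leq P_i(H^4),
\end{equation*}
and since $\pi$ is supported on $H$ it follows that $Q(H^5) \geq 9/10$. On the other hand Lemma \ref{lem.conc} applies to $Q$ with $\epsilon=1/10$. Consequently there is some $g \in H^5$ with
\begin{equation*}
N(g\mu_V-f') \leq 1/10.
\end{equation*}
Put $P_{i+1}:=g^{-1}Q$, so that $f_{i+1}=g^{-1}f'$. If $u \in H^6$ then $gu \in H^{11}$, and
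\begin{equation*}
|Tf_{i+1}(u)-F(u)|=|Tf'(gu)-T(g\mu_V)(gu)| \leq 1/10.
\end{equation*}
This is (c) at stage $i+1$.

By (a) the construction stops at some stage $i \leq 2^J$. Put $f:=f_i$ and $w:=Tf$, so that part (1) of the proposition is (c). Let $\pi$ be the measure in the second alternative of Lemma \ref{lem.it}, and define
\begin{equation*}
B:=\{g \in H: N(gf-\pi \ast f) \leq \eta/2\}.
\end{equation*}
If $g,g' \in B$ and $u \in H^4$ then $g'u \in H^{11}$, and so
\begin{equation*}
|w(g^{-1}g'u)-w(u)|=|T(gf-g'f)(g'u)| \leq N(gf-g'f) \leq \eta,
\end{equation*}
which is part (2).

It remains to bound $|B|$. The measure $\pi$ is $2^{-J}\tau$-subgaussian for $f$, and $2^{-J}\tau \leq 2^{-13}(\eta/2)^2/L$, so $\pi(B) \geq 1/2$ by Lemma \ref{lem.conc}. Conditioning on membership of $B$ gives
\begin{equation*}
\Ent(\pi) \leq \log 2+\pi(B)\log|B|+(1-\pi(B))\log|H| \leq \log 2+\tfrac{1}{2}\log|B|+\tfrac{1}{2}\log|H|.
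\end{equation*}
Comparing this with the lower bound on $\Ent(\pi)$, we find that $|B| \geq \frac{1}{4}e^{-2(J+1)d}|H|$. Since $J=O(\log \eta^{-1})$ and $d=O(L^2)$, the proof is complete.
\end{proof}
We close with some remarks. The iteration may run for as many as $2^J \approx k^2$ steps, and adding up the changes in $Tf_i$ would be useless. It is the subgaussian parameters that we add, and their sum is controlled by the total fall in $\|f_i\|^2$, however many steps there are. One factor of $\log K$ in the final exponent comes from the convexity constant in (\ref{eqn.uc}), and the other from the sum over $x$ in Lemma \ref{lem.conc}.

Several ingredients are borrowed. The function $F$, and the use of an exponent $q$ comparable to $\log K$, come from \cite{San12}, which builds on \cite{CS}. The shape of the iteration follows \cite{San10}. Deducing subgaussian bounds from an inequality such as (\ref{eqn.te}) is the duality of Bobkov and G{\"o}tze \cite{BG}, and giving up some entropy in return for concentration is an idea found in the work of Austin \cite{Aus} and Eldan \cite{Eld}. Smoothed approximants also appear in \cite{HKL}, where they come from an entropy optimisation, and in \cite{JT}, where they are self-consistent weighted averages of translates.

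Finally, in view of (\ref{eqn.box}) it is natural to ask whether Theorem \ref{thm.main} holds with $|S| \geq (2k)^{-O(\log 2K)}|A|$. We have not been able to prove or disprove this, even for bounded $k$, where our bound has the same order as that of Theorem \ref{thm.old}. Combined with Chang's lemma \cite{Cha}, a positive answer would give the polynomial Bogolyubov conjecture in $\F_2^n$ up to a factor of $\log\log K$ in the codimension. The examples in \cite[Theorem 4]{HKL} suggest that almost-periodicity of a two-fold convolution will not by itself take the exponent below $\log^2 K$.

\begin{thebibliography}{99}

\bibitem{Aus}
T.~Austin, \emph{Measure concentration and the weak Pinsker property}, Publ. Math. Inst. Hautes {\'E}tudes Sci. \textbf{128} (2018), 1--119.

\bibitem{BCL}
K.~Ball, E.~A. Carlen and E.~H. Lieb, \emph{Sharp uniform convexity and smoothness inequalities for trace norms}, Invent. Math. \textbf{115} (1994), 463--482.

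\bibitem{BG}
S.~G. Bobkov and F.~G{\"o}tze, \emph{Exponential integrability and transportation cost related to logarithmic Sobolev inequalities}, J. Funct. Anal. \textbf{163} (1999), 1--28.

\bibitem{BGT}
E.~Breuillard, B.~Green and T.~Tao, \emph{The structure of approximate groups}, Publ. Math. Inst. Hautes {\'E}tudes Sci. \textbf{116} (2012), 115--221.

\bibitem{Cha}
M.-C. Chang, \emph{A polynomial bound in Freiman's theorem}, Duke Math. J. \textbf{113} (2002), 399--419.

\bibitem{CS}
E.~Croot and O.~Sisask, \emph{A probabilistic technique for finding almost-periods of convolutions}, Geom. Funct. Anal. \textbf{20} (2010), 1367--1396.

\bibitem{Eld}
R.~Eldan, \emph{Taming correlations through entropy-efficient measure decompositions with applications to mean-field approximation}, Probab. Theory Related Fields \textbf{176} (2020), 737--755.

\bibitem{Fei}
Y.~Fei, \emph{Improved almost-periodicity bounds and the Bogolyubov--Ruzsa lemma}, arXiv:2611.38354.

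\bibitem{HKL}
K.~Hosseini, Z.~Kelley and S.~Lovett, \emph{Improvements and barriers on the Bogolyubov--Ruzsa theorem}, arXiv:2612.03344.

\bibitem{JT}
Y.~Jing and C.-M. Tran, \emph{Convex models and quantitative structures of approximate groups}, arXiv:2612.50744.

\bibitem{QS}
\emph{The quantitative structure of approximate groups}, preprint, arXiv:2612.19666.

\bibitem{San10}
T.~Sanders, \emph{On a non-abelian Balog-Szemer{\'e}di-type lemma}, J. Aust. Math. Soc. \textbf{89} (2010), 127--132.

\bibitem{San12}
T.~Sanders, \emph{On the Bogolyubov--Ruzsa lemma}, Anal. PDE \textbf{5} (2012), 627--655.

\bibitem{Tao}
T.~Tao, \emph{Product set estimates for non-commutative groups}, Combinatorica \textbf{28} (2008), 549--594.

\end{thebibliography}

\end{document}
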